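\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\tp}{\widetilde{\pi}}
\newcommand{\del}{\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\cyc}{cyc}

\begin{document}
\title{Plaquette Projectors and the Classification of Four-Dimensional TQFTs}
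\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complex four-dimensional TQFTs, in the sense of Atiyah, whose
state space on the 3-sphere is one-dimensional. Each is a finite gauge theory,
possibly with fermionic charges, and is determined by its invariants of closed
manifolds. We assume neither unitarity nor an extension to higher codimension.
In particular, every unitary four-dimensional TQFT is a direct sum of finite
gauge theories.
\end{abstract}
\maketitle

\section*{Introduction}
Kitaev's lattice model \cite{Ki} is a finite gauge theory written in terms of
commuting projectors. Its plaquette projector tests whether the holonomy around
a face is trivial. Balsam and Kirillov \cite{BK} identified this model, with its
excitations, with Turaev--Viro theory. Their central observation is that the
plaquette projector has a topological description: it inserts a loop colored by
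$\sum_i d_iV_i/\sum_i d_i^2$, which up to a scalar is the color that represents
surgery. In this form the projector no longer mentions the gauge field.

In dimension four, finite gauge theories \cite{DW,FQ} are expected to be
essentially the only topological field theories. Lan, Kong and Wen
\cite{LKW,LW} proposed such a classification of $(3+1)$-dimensional topological
orders, and Johnson-Freyd \cite{JF} established a higher-categorical version.
These works take as given a higher category of particles and strings. Less is
known for a theory that only satisfies Atiyah's axioms \cite{At}. Reutter
\cite{Re} proved that if the algebras $Z(S^3)$ and $Z(S^2\times S^1)$ are
semisimple, then $Z$ does not distinguish stably diffeomorphic manifolds.
Reutter and Schommer-Pries \cite{RS} proved that generalized Dijkgraaf--Witten
theories attain this bound for manifolds with finite fundamental group. McNamara
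and Wang \cite{MW} showed that a unitary theory is determined by its closed
invariants. These results do not say which theories exist. As far as we know,
that question has been open even in the unitary case.

This paper answers it for all theories with $\dim Z(S^3)=1$, and hence for all
theories with $Z(S^3)$ semisimple. We prove that on closed connected manifolds
$$
Z(M)=\frac{\la^{\chi(M)}}{|G|}\sum_{\ph}\om([M,\ph]).
$$
Here $G$ is a finite group with a central element $z$ such that $z^2=1$, the sum
is over based $G$-gauge fields twisted by $z$, and $\om$ is a character of their
bordism group (Theorem~\ref{t:main1}). We then prove that these data classify
$Z$ as a functor (Theorem~\ref{t:main2}). Theories with non-semisimple $Z(S^3)$
are not treated.

The method parallels the observation of \cite{BK}, read backwards. In an abstract
TQFT we \emph{define} plaquette projectors by surgery on circles. Their joint
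eigenspaces, the analogs of the excited sectors, turn out to be labeled by
finite quotients of the fundamental group of the frame bundle, and the gauge
group is recovered from these.

Several ideas are borrowed. Extracting idempotents from a gluing matrix of
finite rank comes from \cite{FLS}. The passage from surgery to bordism is
Kreck's \cite{Kr}. M\"obius inversion of homomorphism counts weighted by bordism
classes appears in \cite{RS,SW}. The comparison of $n!$ with exponential growth
follows \cite{De,EP}. The use of the Doplicher--Roberts theorem on a bordism
category is that of \cite{MW}. Sections 1 and 2 collect standard material, and
the new arguments are in Sections 3--5.

\section{Frame bundles and gauge fields}

\subsection{Basic definitions}
Manifolds are smooth, compact and oriented. A \emph{pair} is a group with a
central element $z$ such that $z^2=1$; we allow $z=1$. Homomorphisms of pairs
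must preserve $z$, and $\Hom$ and $\Aut$ always refer to these. A \emph{subpair}
is a subgroup containing $z$. The quotient of a pair by any normal subgroup is
again a pair.

For a connected manifold $W$ of dimension at least $3$, let $\Fr W$ be the
bundle of oriented frames, and put
$$
\tp(W)=\pi_1(\Fr W).
$$
This is a pair, with $z$ the image of the nontrivial loop in a fiber. We have
$\tp(W)/\langle z\rangle=\pi_1(W)$, and a spin structure gives a splitting
$\tp(W)\simeq\pi_1(W)\times\ZZ/2$. By van Kampen's theorem, for 4-manifolds
\begin{equation}\label{e:vk}
\Hom(\tp(W\#W'),Q)=\Hom(\tp(W),Q)\times\Hom(\tp(W'),Q).
\end{equation}
We write $\ph*\ph'$ for the homomorphism corresponding to $(\ph,\ph')$.

\subsection{Framed circles}
Let $W$ be a connected 4-manifold. A \emph{framed circle} is an
orientation-preserving embedding of $S^1\times B^3$ in the interior of $W$. Its
derivative along the core is a loop in $\Fr W$. The \emph{class} of the circle
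is $z$ times this loop; it is a conjugacy class in $\tp(W)$. A \emph{link} is a
finite family of disjoint framed circles. Surgery on a link $L$ replaces each
$S^1\times B^3$ by $D^2\times S^2$, and we denote the result by $W_L$.

\begin{lemma}\label{l:links}\par\noindent
\begin{enumerate}
\item Any finite list of classes is realized by a link, which is unique up to
ambient isotopy.
\item $\tp(W_L)$ is the quotient of $\tp(W)$ by the normal closure of the
classes of $L$. The same holds for the five-dimensional trace of the surgery.
\item Surgery on a circle of trivial class gives $W\#(S^2\times S^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In dimension four, a generic homotopy of a closed 1-manifold is an isotopy.
Since $\pi_1SO(3)\to\pi_1SO(4)$ is an isomorphism, the loop in $\Fr W$ records
exactly the homotopy class of the framed curve. This gives (1).

Removing $L$ does not change $\tp$. Along $\del D^2\times\{pt\}$ the tangent
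frame makes one full turn relative to a frame that extends over the disk. So
gluing in $D^2\times S^2$, or the handle $D^2\times B^3$, imposes precisely the
relation that the class is trivial. This gives (2). It also shows that the
standard circle in $S^4=S^1\times B^3\cup D^2\times S^2$ has trivial class, so
(3) follows from (1).
\end{proof}

\subsection{Structures and bordism}
Let $Q$ be a finite pair. A \emph{$Q$-structure} on a manifold $W$ of dimension
at least $3$ is a principal $Q$-bundle over $\Fr W$ with holonomy $z$ along the
nontrivial loop in each fiber. If $z=1$, this is a $Q$-bundle on $W$. Otherwise
it is a $\mathrm{Spin}\times_{\ZZ/2}Q$-structure. On a connected manifold,
structures trivialized at a base point correspond to elements
$\ph\in\Hom(\tp(W),Q)$, and we use the same letter for both.

These are stable tangential structures; see \cite{St} for the general theory.
Let $\Om(Q)$ be their bordism group in dimension four, and $[M,\ph]$ the class
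of a closed manifold. The class is additive under connected sum. By
Lemma~\ref{l:links}(2), it is unchanged by surgery on a circle whose class lies
in $\ker\ph$. Every structure on $S^1\times S^3$ extends over $S^1\times B^4$.
Hence every element of $\Om(Q)$ has a representative $(M,\ph)$ with $M$
connected and $\ph$ surjective.

The classifying space of $Q$-structures fibers over $BSO$ with fiber $BQ$, which
is rationally acyclic and of finite type. So $\Om(Q)$ is finitely generated and
the signature
$$
\sign\colon\Om(Q)\to\ZZ
$$
has finite kernel. The $K3$ surface has $\tp=\ZZ/2$, so it carries a unique
$Q$-structure. Its class $\kappa$ has infinite order and generates a subgroup of
finite index in $\Om(Q)$.

We also need relative classes. Let $W,W'$ be 4-manifolds with the same boundary
$Y$ and with structures $\ph,\ph'$. An isomorphism $f\colon\ph|_Y\to\ph'|_Y$
defines a structure on $W\cup_Y-W'$, whose class we denote by
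$\delta(\ph,\ph',f)$. A double bounds $W\times I$, and gluing along
$W'\times I$ gives
\begin{equation}\label{e:delta}
\delta(\ph,\ph',f)+\delta(\ph',\ph'',f')=\delta(\ph,\ph'',f'f).
\end{equation}

\section{Topological field theories}

\subsection{Simple theories}
A \emph{TQFT} is a symmetric monoidal functor $Z$ from the category of closed
3-manifolds and four-dimensional bordisms to complex vector spaces. A 4-manifold
$W$ gives a vector $Z(W)\in Z(\del W)$, and $\dim Z(Y)=Z(Y\times S^1)$. The
theory is \emph{unitary} if the state spaces have inner products, compatible
with tensor products, for which reversed bordisms give adjoint operators.

We call $Z$ \emph{simple} if $\dim Z(S^3)=1$. If the commutative Frobenius
algebra $Z(S^3)$ is semisimple, then $Z$ is a direct sum of simple theories
\cite{Sa}. A unitary theory is a direct sum of simple unitary ones \cite{DJ}.

From now on $Z$ is simple. The ball spans $Z(S^3)$, so
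$$
s=Z(S^4)\ne0,
$$
and the cylinder $S^3\times I$ acts as $s^{-1}$ times two balls. Therefore
\begin{equation}\label{e:sum}
\text{removing two balls and gluing in $S^3\times I$ multiplies $Z$ by $s^{-1}$.}
\end{equation}

Let $H_n=\natural^n(S^1\times B^3)$ and $Y_n=\del H_n=\#^n(S^1\times S^2)$.

\begin{lemma}\label{l:growth}
The number $\rho=\limsup_n(\dim Z(Y_n))^{1/n}$ is finite.
\end{lemma}
\begin{proof}
Write $Y_n$ as a chain of $n$ twice-punctured copies of $S^1\times S^2$ capped
by two balls, and multiply by $S^1$. This expresses $Z(Y_n\times S^1)$ as a
matrix coefficient of the $n$-th power of a fixed operator on
$Z(S^2\times S^1)$.
\end{proof}

For $\alpha,\beta\in\CC^\times$ there is a theory $E_{\alpha,\beta}$ with all
state spaces equal to $\CC$ and
$E_{\alpha,\beta}(W)=\alpha^{\chi(W)}\beta^{\sign(W)}$. It is a functor because
$\chi$ and $\sign$ are additive under gluing along closed 3-manifolds.

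\subsection{Finite gauge theories}
For a finite pair $Q$, a homomorphism $\om\colon\Om(Q)\to\CC^\times$ and a
closed connected 4-manifold $M$, put
$$
T_{Q,\om}(M)=\sum_{\ph\in\Hom(\tp(M),Q)}\om([M,\ph]).
$$
By \eqref{e:vk}, $T_{Q,\om}$ is multiplicative under connected sum. It equals
$1$ on $S^4$ and on $S^2\times S^2$, and it equals $|Q|$ on $S^1\times S^3$.

\begin{definition}
A \emph{gauge datum} $(G,\om,\la)$ consists of a finite pair $G$, a homomorphism
$\om\colon\Om(G)\to\CC^\times$ and a number $\la\in\CC^\times$. Its
\emph{partition function} is
\begin{equation}\label{e:zeta}
\zeta(M)=\frac{\la^{\chi(M)}}{|G|}\,T_{G,\om}(M)
\end{equation}
for connected $M$, extended multiplicatively to disjoint unions. Two data are
\emph{equivalent} if they are related by an isomorphism of pairs, possibly
followed by $(\om,\la)\mapsto((-1)^{\sign}\om,-\la)$. A \emph{finite gauge
theory} is a TQFT whose closed invariants are given by \eqref{e:zeta}.
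\end{definition}

Equivalent data have the same partition function, since $\chi\equiv\sign$ modulo
$2$. Tensoring with $E_{\alpha,\beta}$ replaces $(\om,\la)$ by
$(\beta^{\sign}\om,\alpha\la)$. Path-integral constructions of such theories can
be found in \cite{FQ,RS}; an independent proof of existence is included in
Section~\ref{s:boundary}.

\begin{example}
If $z=1$, then $\Om(G)=\ZZ\oplus H_4(G;\ZZ)$, and we obtain Dijkgraaf--Witten
theories multiplied by $E_{\alpha,\beta}$. If $G=\{1,z\}$ with $z\ne1$, the sum
in \eqref{e:zeta} runs over spin structures.
\end{example}

\section{Plaquette projectors}

\subsection{The normalizing constant}
Surgery on a circle can be normalized to a projector only if
$Z(S^2\times S^2)\neq0$. For theories that are semisimple in Reutter's sense,
this is proved in \cite{Re}. We need it in general.

\begin{theorem}\label{t:nonzero}
For every simple TQFT, $Z(S^2\times S^2)\ne0$.
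\end{theorem}

The rule $Z_2(F)=Z(F\times S^2)$ is a two-dimensional TQFT. It makes
$A=Z(S^1\times S^2)$ a commutative Frobenius algebra, whose counit $\eps$
satisfies $\eps(1)=Z(S^2\times S^2)$. Suppose the components of a link $L$ in a
closed manifold $M$ are labeled by $x_1,\dots,x_k\in A$. Evaluating $Z$ of the
link exterior on these vectors gives a number $Z(M;L,x)$.

Changing the framing of a component acts on its label by an involution $\theta$
of $A$, induced by the nontrivial loop in $SO(3)$. There is a map from the pair
of pants to $SO(3)$ that is nontrivial on exactly one input and on the output.
Hence $\theta(xy)=\theta(x)y$. Thus $\theta$ is multiplication by a square root
of $1$, and it acts by a sign on each local factor of $A$.

Let $M_m=\#^m(S^1\times S^3)$, and fix a splitting $\tp(M_m)=F_m\times\ZZ/2$,
where $F_m$ is the free group. Consider words $w_1,\dots,w_k$ in which,
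altogether, each generator occurs once with exponent $+1$ and once with exponent
$-1$. Let $L(w)\subset M_m$ be the link with classes $w_j\in F_m\subset\tp(M_m)$.
Glue polygons with boundary words $w_j$ into a closed oriented surface. Let $v$
be its number of vertices, and let $F$ be a regular neighborhood of its
1-skeleton. Then $F$ consists of $v$ disks and $m$ bands, and its boundary
circles spell the words $w_j$.

\begin{lemma}\label{l:ribbon}
If $x_1,\dots,x_k$ lie in one local factor of $A$, then
$$
Z(M_m;L(w),x)=s^{1-v}\,Z_2(F)(x_1,\dots,x_k).
$$
\end{lemma}
\begin{proof}
The exterior of the link $\del F\times B^3$ in $\del(F\times B^3)$ is
$F\times S^2$, so this labeled link has value $Z_2(F)(x_1,\dots,x_k)$. The
manifold $F\times B^3$ has $v$ 0-handles and $m$ 1-handles. Join its 0-handles
by a tree of $v-1$ further 1-handles, away from the link. The boundary becomes
$M_m$, the components represent the words $w_j$ in $F_m$, and the value is
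multiplied by $s^{1-v}$, by \eqref{e:sum}.

It remains to compare framings. A trivialization of $TF$ gives a section of the
frame bundle over $F\times\{pt\}$. Relative to this section, the tangent frames
of $\del F$ make a total of $\pm\chi(F)\equiv k\pmod2$ turns. The definition of
the class contributes one more factor $z$ for each of the $k$ components. So the
classes sum to zero in $H_1(\Fr M_m;\ZZ/2)$. Our link therefore differs from
$L(w)$ in the framings of an even number of components, and the corresponding
signs cancel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:nonzero}]
We have $M_m=H_m\cup-H_m$, and any class can be represented in either half.
Suppose that $L_p$ and $L'_q$ are labeled links in the two halves, indexed by
$p,q\in S_n$. Then the matrix of values of $L_p\cup L'_q$ has rank at most
$\dim Z(Y_m)$. By Lemma~\ref{l:growth}, if $m\le2n$ and $n$ is large, this
matrix is singular. We use this twice.

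\emph{Step 1: $A$ is semisimple.} Otherwise some local factor, with unit $e$,
has a nonzero maximal ideal. Take $x\neq0$ in its socle. Then $x^2=0$, and
$\eps(x)\ne0$ because the Frobenius form is nondegenerate. Let $m=2n$, with
generators $g_i,y_i$. Let $L_p$ consist of the words $y_ig_{p(i)}^{-1}$, labeled
by $x$. Let $L'_q$ consist of the words $g_{q(i)}y_i^{-1}$, labeled by $e$.

A cycle of length $l$ of $q^{-1}p$ gives $2l$ bigons, which form a sphere. The
corresponding component of $F$ is a sphere with $2l$ holes, and it contributes
the factor $\eps(x^l)$. By Lemma~\ref{l:ribbon}, the matrix is diagonal with
nonzero diagonal entries, a contradiction.

\emph{Step 2: each primitive idempotent $e\in A$ has $\eps(e)=s^2d^2$ for a
nonzero integer $d$.} Write $\eps(e)=\sigma^2$, where $\sigma\ne0$, and put
$d=\sigma/s$. With all boundary circles labeled by $e/\sigma$, a surface $F$ has
value $\sigma^{\chi(F)}$. Let $m=n$, and use this label on every component. Let
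$L_p$ have one word $g_ig_{p(i)}g_{p^2(i)}\cdots$ for each cycle of $p$. Let
$L'_q$ consist of the inverses of the words of $L_q$.

In the glued surface, the end of the edge $g_i$ is identified with the start of
$g_{p(i)}$ and with the start of $g_{q(i)}$. So $v$ equals the number of cycles
$\cyc(q^{-1}p)$, and $\chi(F)=v-n$. The matrix entries are
$$
s^{1-v}\sigma^{v-n}=s\,\sigma^{-n}\,d^{\,\cyc(q^{-1}p)}.
$$
Up to a scalar, this is the matrix of multiplication by
$\sum_pd^{\cyc(p)}p$ in $\CC[S_n]$. That element equals
$\prod_{j=1}^n(d+J_j)$, where the Jucys--Murphy elements $J_j$ have integer
eigenvalues \cite{Ju}. It is invertible unless $d\in\ZZ$, which proves Step 2.

Summing over the primitive idempotents gives $\eps(1)=s^2\sum d^2\ne0$.
\end{proof}

After tensoring $Z$ with a suitable $E_{\alpha,1}$, we may assume that
\begin{equation}\label{e:norm}
Z(S^2\times S^2)=Z(S^4).
\end{equation}
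We do so for the rest of this section. By \eqref{e:sum}, connected sum with
$S^2\times S^2$ then has no effect on $Z$.

\subsection{Projectors and sectors}
Let $W$ be a connected 4-manifold, possibly with boundary. Let $\K$ be the set
of normal closures of finite subsets of $\tp(W)$. For $K\in\K$, choose a link
$L$ whose classes normally generate $K$, and put
$$
m_W(K)=Z(W_L)\in Z(\del W).
$$
Adding a component with class in $K$ changes $W_L$ by a connected sum with
$S^2\times S^2$, by Lemma~\ref{l:links}. Comparing two links with their union
shows that $m_W(K)$ does not depend on $L$.

The set $\K$ is a commutative monoid under the product of subgroups. For
$\gamma\in\tp(W)$, the \emph{plaquette projector} $B_\gamma\in\CC[\K]$ is the
normal closure of $\gamma$. These elements are commuting idempotents, as in
Kitaev's model. The next lemma decomposes $Z(W)$ into sectors on which each
$B_\gamma$ is $0$ or $1$.

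\begin{lemma}\label{l:sectors}
There is a unique finitely supported function $\mu_W$, from the set of normal
subgroups of $\tp(W)$ to $Z(\del W)$, such that
\begin{equation}\label{e:sectors}
m_W(K)=\sum_{N\supset K}\mu_W(N)\qquad\text{for all }K\in\K.
\end{equation}
If $\pi_1(W)$ has $n$ generators, the support of $\mu_W$ has at most
$\dim Z(\del W)\cdot\dim Z(Y_n)$ elements.
\end{lemma}
\begin{proof}
For a normal subgroup $N$, let $1_N(K)$ be $1$ if $K\subset N$ and $0$
otherwise. The functions $1_N$ are distinct characters of the monoid $\K$, so
they are linearly independent. This gives uniqueness.

Embed $H_n$ in $W$ so that it carries generators of $\pi_1(W)$. Every class is
represented inside $H_n$, and by general position also outside it. Let $\xi$ be
a linear functional on $Z(\del W)$. Placing a link for $K$ inside and a link for
$K'$ outside shows that the bilinear form $\xi(m_W(KK'))$ on $\CC[\K]$ factors
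through $Z(Y_n)$. Its radical $J$ is therefore an ideal of codimension
$r\le\dim Z(Y_n)$.

The algebra $\CC[\K]/J$ is spanned by commuting idempotents, so it is isomorphic
to $\CC^r$. Hence $\xi\circ m_W$ is a linear combination of $r$ characters of
$\K$. Let $h$ be any character of $\K$, and put $N=\{\gamma: h(B_\gamma)=1\}$.
This set is invariant under conjugation and contains $1$. It is a subgroup
because $B_\gamma B_{\gamma'}B_{\gamma^{-1}\gamma'}=B_\gamma B_{\gamma'}$.
Moreover $h=1_N$, since the $B_\gamma$ generate $\K$. Now let $\xi$ run over a
basis.
\end{proof}

For a surjection $\ph\colon\tp(W)\to Q$ onto a pair, we write
$\mu(W,\ph)=\mu_W(\ker\ph)$. Put $u=Z(K3)/s$.

\begin{lemma}\label{l:moves}
Let $\ph\colon\tp(W)\to Q$ be surjective.
\begin{enumerate}
\item If the classes of $L$ lie in $\ker\ph$, then $\mu(W_L,\ph)=\mu(W,\ph)$.
\item For every $\ph'\in\Hom(\tp(S^1\times S^3),Q)$, we have
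$\mu(W\#(S^1\times S^3),\ph*\ph')=\mu(W,\ph)$.
\item $\tp(W\#K3)=\tp(W)$, and $\mu(W\#K3,\ph)=u\,\mu(W,\ph)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $m_{W_L}$ is the restriction of $m_W$ to subgroups that contain the
classes of $L$. So (1) follows from uniqueness in Lemma~\ref{l:sectors}.
Likewise, (3) follows from $m_{W\#K3}=u\,m_W$.

For (2), let $x\in\tp(S^1\times S^3)$ lift the generator of $\pi_1$. Choose
$w\in\tp(W)$ with $\ph(w)=\ph'(x)$. The class $xw^{-1}$ lies in the kernel of
$\ph*\ph'$. It is represented by a circle that crosses $\{pt\}\times S^3$
exactly once. The 2-handle attached along this circle cancels the 1-handle that
produced $W\#(S^1\times S^3)$ from $W$. So the surgery returns $(W,\ph)$, and
(1) applies.
\end{proof}

\begin{lemma}\label{l:finite}
If $\ph\colon\tp(W)\to Q$ is surjective and $\mu(W,\ph)\ne0$, then $Q$ is finite
and $|Q|\le\rho$.
\end{lemma}
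\begin{proof}
Let $\pi_1(W)$ have $n$ generators. The homomorphism $\ph$ has one extension to
$\tp(W\#M_k)$ for each element of $Q^k$. These extensions have distinct kernels,
because $\ph$ is surjective. By Lemma~\ref{l:moves}(2), all these kernels lie in
the support of $\mu_{W\#M_k}$. Hence
$$
|Q|^k\le\dim Z(\del W)\cdot\dim Z(Y_{n+k}).
$$
Take $k$-th roots and let $k\to\infty$.
\end{proof}

\begin{lemma}\label{l:bordism}
Let $W,W'$ be connected 4-manifolds with the same boundary, possibly empty. Let
$\ph,\ph'$ be surjections onto a finite pair $Q$. If $\delta(\ph,\ph',f)=0$ for
some isomorphism $f$ of the boundary structures, then
$\mu(W,\ph)=\mu(W',\ph')$.
\end{lemma}
\begin{proof}
There is a five-dimensional bordism $X$ from $W$ to $W'$, relative to the
boundary, carrying a $Q$-structure that extends $\ph$ and $\ph'$. We may take
$X$ connected. Choose a handle decomposition with no handles of index $0$ or
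$5$, ordered by index. Let $W''$ be the level between the 2-handles and the
3-handles, and let $\ph''$ be the structure on it.

The 1-handles change $W$ by connected sums with $S^1\times S^3$. The 2-handles
perform surgeries on circles. The classes of these circles lie in the kernel,
since the structure extends over the handles. At every stage the manifold is
connected and the homomorphism to $Q$ is surjective. So Lemma~\ref{l:moves}
gives $\mu(W,\ph)=\mu(W'',\ph'')$. The dual decomposition gives
$\mu(W',\ph')=\mu(W'',\ph'')$.
\end{proof}

\section{The main theorem: closed manifolds}

We can now determine the invariants of closed manifolds.

\begin{theorem}\label{t:main1}
Let $Z$ be a simple four-dimensional TQFT. There is a gauge datum $(G,\om,\la)$,
unique up to equivalence, such that every closed connected 4-manifold $M$
satisfies
$$
Z(M)=\frac{\la^{\chi(M)}}{|G|}\sum_{\ph\in\Hom(\tp(M),G)}\om([M,\ph]).
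$$
\end{theorem}

By Theorem~\ref{t:nonzero}, we may assume \eqref{e:norm} and look for a datum
with $\la=1$. We first prove a weaker statement.

\begin{lemma}\label{l:span}
On closed connected manifolds, $Z$ is a finite linear combination of the
functions $T_{Q,\om}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:bordism}, each finite pair $Q$ has a function
$a_Q\colon\Om(Q)\to\CC$ such that $\mu(M,\ph)=a_Q([M,\ph])$ for all surjective
$\ph$. Take the trivial subgroup for $K$ in \eqref{e:sectors}. By
Lemma~\ref{l:finite},
\begin{equation}\label{e:expand}
Z(M)=\sum_{|Q|\le\rho}\frac1{|\Aut Q|}\sum_{\ph\text{ onto }Q}a_Q([M,\ph]),
\end{equation}
where $Q$ runs over a finite set of isomorphism classes.

Lemma~\ref{l:moves}(3) gives $a_Q(x+\kappa)=u\,a_Q(x)$. If $u$ were zero, every
$a_Q$ would vanish, contradicting $Z(S^4)\ne0$. So we can choose a homomorphism
$\om_0\colon\Om(Q)\to\CC^\times$ with $\om_0(\kappa)=u$. The function
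$a_Q/\om_0$ descends to the finite group $\Om(Q)/\ZZ\kappa$. By Fourier
expansion, $a_Q$ is a finite linear combination of homomorphisms
$\om\colon\Om(Q)\to\CC^\times$.

Thus \eqref{e:expand} is a finite linear combination of the sums
$$
S_{Q,\om}(M)=\sum_{\ph\text{ onto }Q}\om([M,\ph]).
$$
Sorting homomorphisms by their image gives
$T_{Q,\om}=\sum_{Q'}S_{Q',\om'}$, where $Q'$ runs over the subpairs of $Q$ and
$\om'$ is the pullback of $\om$. By induction on $|Q|$, each $S_{Q,\om}$ is a
linear combination of functions $T_{Q',\om'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main1}]
Closed connected 4-manifolds form a commutative monoid under connected sum. The
function $Z/s$ is a character of this monoid by \eqref{e:sum}, and so is each
$T_{Q,\om}$. Distinct characters of a monoid are linearly independent.
Lemma~\ref{l:span} therefore forces $Z/s=T_{G,\om}$ for a single $(G,\om)$.
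Evaluating on $S^1\times S^3$, where $Z$ takes the value $\dim Z(S^3)=1$, gives
$s=1/|G|$. This proves existence.

For uniqueness, note that $\la^2=Z(S^2\times S^2)/Z(S^4)$. So it is enough to
compare two data with $\la=1$. For such a datum, $m_M(K)$ is the sum of
$\om([M,\ph])/|G|$ over those $\ph$ that kill $K$. Hence
\begin{equation}\label{e:aQ}
a_Q(x)=\frac1{|G|}\sum_{i\colon Q\hookrightarrow G}\om(i_*x),
\end{equation}
where $i$ runs over the injective homomorphisms of pairs. Taking $x=0$ shows
that $G$ is the unique largest pair with $a_G(0)\ne0$. Taking $Q=G$, and using
the linear independence of characters of $\Om(G)$, shows that $\om$ is
determined up to $\Aut G$.
\end{proof}

\begin{corollary}
For a simple theory, $\dim Z(S^1\times S^2)$ is the number of conjugacy classes
of $G$. For each $r$, the simple theories with $\dim Z(S^1\times S^2)=r$ have
only finitely many partition functions, up to factors
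$\alpha^\chi\beta^{\sign}$.
\end{corollary}
\begin{proof}
Every structure on $T^2\times S^2$ extends over $T^2\times B^3$. So
$Z(T^2\times S^2)$ is the number of commuting pairs of elements of $G$ divided
by $|G|$, which is the number of conjugacy classes. By Landau's theorem, only
finitely many finite groups have $r$ conjugacy classes. Finally, $\om$ is
determined up to $\beta^{\sign}$ by its restriction to the finite group
$\ker(\sign)$.
\end{proof}

\section{The main theorem: manifolds with boundary}\label{s:boundary}

\subsection{Statement of the theorem}
For non-unitary theories, equality of closed invariants does not formally imply
an isomorphism of functors. In the present case the implication holds.

\begin{theorem}\label{t:main2}
Theorem~\ref{t:main1} defines a bijection between isomorphism classes of simple
four-dimensional TQFTs and equivalence classes of gauge data. A simple theory
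admits a unitary structure if and only if its datum is equivalent to one with
$\la>0$ and $|\om|=1$.
\end{theorem}

The function $|\om|$ is trivial on the finite group $\ker(\sign)$, so it has the
form $\beta^{\sign}$ with $\beta>0$. Tensoring with the theories
$E_{\alpha,\beta}$ thus reduces the bijection to the following claim: \emph{if
$\la=1$ and $|\om|=1$, there is exactly one TQFT with partition function
$\zeta$, up to isomorphism.} Such a TQFT is simple, since
$\zeta(S^1\times S^3)=1$. We fix such a datum and write $\Om=\Om(G)$.

\subsection{Lemma on null vectors}
Let $Y$ be a closed 3-manifold. On formal linear combinations of 4-manifolds
with boundary $Y$, define a sesquilinear form by
$$
\langle W',W\rangle=\zeta(W\cup_Y-W').
$$

\begin{lemma}\label{l:null}
This form is Hermitian, positive semidefinite and of finite rank. If $Z$ is any
TQFT with partition function $\zeta$ and $\langle w,w\rangle=0$, then $Z(w)=0$.
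\end{lemma}
\begin{proof}
The case $Y=\varnothing$ is clear, so let $Y\ne\varnothing$. Joining two
components of $W$ by a connected sum multiplies both $Z(W)$ and
$\langle W',W\rangle$ by $|G|$. We may therefore consider only connected $W$.

\emph{Step 1: the form.} Let $(W,\ph)$ have boundary structure $P$. By
\eqref{e:delta}, the map $f\mapsto\om(\delta(\ph,\ph,f))$ is a character of
$\Aut P$ that does not depend on the filling $(W,\ph)$. Call $P$
\emph{admissible} if it has a filling and this character is trivial. There are
finitely many admissible $P$ up to isomorphism. Choose a connected filling
$(W_P,\ph_P)$ for each, and put
$$
c_P(W)=\sum_{\ph:\ \ph|_Y\simeq P}\om(\delta(\ph,\ph_P,f)).
$$
Here $\ph\in\Hom(\tp(W),G)$, and $f$ is any isomorphism $\ph|_Y\to P$; by
admissibility the choice of $f$ does not matter.

A triple $(\ph,\ph',f)$ is the same as a structure on $W\cup_Y-W'$ trivialized
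at two base points. The sum over $f$ vanishes unless the two boundary structures
are isomorphic and admissible. Using \eqref{e:delta} and $|\om|=1$, we get
\begin{equation}\label{e:positive}
\langle W',W\rangle=\frac1{|G|^2}\sum_{\ph,\ph',f}\om(\delta(\ph,\ph',f))
=\frac1{|G|^2}\sum_P|\Aut P|\,\overline{c_P(W')}\,c_P(W).
\end{equation}
This proves the first assertion. It also shows that $\langle w,w\rangle=0$
exactly when $c_P(w)=0$ for all $P$.

\emph{Step 2: vectors attached to gauge fields.} Now let $Z$ have partition
function $\zeta$. Then \eqref{e:norm} holds, $s=1/|G|$ and $u=\om(\kappa)$. For
$x\in\Om$, choose a closed connected $M$ and a surjection
$\psi\colon\tp(M)\to G$ with $[M,\psi]=x$. For any $\ph\in\Hom(\tp(W),G)$, put
$$
v(\ph,x)=\mu(W\#M,\ph*\psi)\in Z(Y).
$$
By Lemma~\ref{l:bordism}, this vector does not depend on $(M,\psi)$. The same
lemma gives
$$
v(\ph,x)=v\bigl(\ph',x+\delta(\ph,\ph',f)\bigr)
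$$
for every $(W',\ph')$ and every isomorphism $f$ of the boundary structures.

By Lemma~\ref{l:moves}(3), the function $x\mapsto\om(x)^{-1}v(\ph,x)$ descends
to the finite group $\Om/\ZZ\kappa$. Let $v(\ph)$ be its average. Then
\begin{equation}\label{e:v}
v(\ph)=\om(\delta(\ph,\ph',f))\,v(\ph').
\end{equation}
In particular, $v(\ph)=0$ unless $\ph|_Y$ is admissible.

\emph{Step 3: recovering $Z(W)$.} The group $\tp(Y_n\times S^1)$ is generated by
$z$ and $n+1$ other elements. So
$\dim Z(Y_n)=\zeta(Y_n\times S^1)\le|G|^n$, and therefore $\rho\le|G|$.

For a link $L$ in $M$, we have $Z(W\#M_L)=Z(W)Z(M_L)/s$. Expand both sides by
\eqref{e:sectors} and compare the coefficients of $1_{\ker\psi}$. This gives
$$
\sum_N\mu_{W\#M}(N)=Z(W)\,\mu(M,\psi)/s,
$$
where $N$ runs over the normal subgroups of $\tp(W\#M)$ whose preimage in
$\tp(M)$ is $\ker\psi$. The quotient by such an $N$ contains $G$. If
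$\mu_{W\#M}(N)\ne0$, then this quotient equals $G$, by Lemma~\ref{l:finite}.
Hence $N=\ker(\ph*\psi)$ for a unique $\ph$. Together with \eqref{e:aQ}, we
obtain
$$
\sum_\ph v(\ph,x)=Z(W)\sum_{i\in\Aut G}\om(i_*x).
$$
Multiply by $\om(x)^{-1}$ and average over $\Om/\ZZ\kappa$. The right side
becomes $t\,Z(W)$, where $t\ge1$ is the number of automorphisms of $G$ that
preserve $\om$. By \eqref{e:v},
$$
Z(W)=\frac1t\sum_\ph v(\ph)=\frac1t\sum_Pc_P(W)\,v(\ph_P).
$$
So $Z(w)=0$ whenever all $c_P(w)$ vanish.
\end{proof}

\subsection{Proof of the theorem}
We use two results from Tannakian theory. Let $\T$ be a symmetric tensor
$C^*$-category with duals, direct sums, subobjects, finite-dimensional morphism
spaces and $\End(\mathbf1)=\CC$. Such a category is semisimple.
\begin{enumerate}
\item[(a)] If every nonzero object has positive categorical dimension, there is
a symmetric monoidal $*$-functor from $\T$ to finite-dimensional Hilbert spaces
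\cite{DR,Mu}.
\item[(b)] If $\T$ has countably many simple objects, any two $\CC$-linear
symmetric monoidal functors from $\T$ to finite-dimensional vector spaces are
isomorphic. Indeed, by \cite[Theorem 3.2]{DM} the isomorphisms between them are
represented by a nonzero commutative algebra. This algebra has countable
dimension, so it has a homomorphism to $\CC$.
\end{enumerate}

Take the linear span of the bordism category, with $*$ given by reversal. A
bordism $Y\to Y'$ is a manifold with boundary $-Y\sqcup Y'$, so
Lemma~\ref{l:null} gives a form on each morphism space. The value
$\langle f,g\rangle$ is $\zeta$ of the categorical trace of $f^*g$. The pairing
of a composite or a tensor product with a bordism is a pairing of one of its
factors with another bordism. Hence the null morphisms form a tensor ideal that
is closed under $*$.

In the quotient, morphism spaces are finite-dimensional,
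$\End(\varnothing)=\CC$, and the trace form is positive definite. After adding
direct sums and images of projections, we obtain a category $\T$ as above. It
has countably many simple objects. The dimension of the image of a nonzero
projection $p$ is $\langle p,p\rangle>0$.

By (a), there is a unitary TQFT with partition function $\zeta$. By
Lemma~\ref{l:null}, every TQFT with partition function $\zeta$ kills the null
morphisms, and so extends to a symmetric monoidal functor on $\T$. By (b), all
such theories are isomorphic. This proves the claim, and with it the bijection.

Since $E_{\la,1}$ is unitary for $\la>0$, every datum with $\la>0$ and $|\om|=1$
gives a unitary theory. Conversely, let $Z$ be unitary. Then
$Z(S^4)=\la^2/|G|$ is positive, so we may take $\la>0$. The identity
$Z(-K3)=\overline{Z(K3)}$ gives $|\om(\kappa)|=1$. Since $\ZZ\kappa$ has finite
index in $\Om$, it follows that $|\om|=1$. \qed

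\begin{corollary}
Every four-dimensional TQFT with $Z(S^3)$ semisimple is isomorphic to a direct
sum of finite gauge theories. This includes every unitary theory.
\end{corollary}

The classification also determines what these theories detect, with no
restriction on the fundamental group.

\begin{corollary}
Two closed connected 4-manifolds $M,M'$ have the same invariant in every simple
TQFT if and only if $\chi(M)=\chi(M')$ and, for every finite pair $G$, the
multisets
$$
\{[M,\ph]:\ph\in\Hom(\tp(M),G)\}\quad\text{and}\quad
\{[M',\ph']:\ph'\in\Hom(\tp(M'),G)\}
$$
in $\Om(G)$ coincide.
\end{corollary}
\begin{proof}
Sufficiency follows from Theorem~\ref{t:main1}. For necessity, the theories
$E_{\alpha,1}$ detect $\chi$, and every gauge datum occurs by
Theorem~\ref{t:main2}. Finally, the homomorphisms $\Om(G)\to\CC^\times$ separate
the elements of the group ring of $\Om(G)$.
\end{proof}

\begin{thebibliography}{LKW}
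\bibitem[At]{At} M. Atiyah, \emph{Topological quantum field theories}, Publ.
Math. IH\'ES 68 (1988).
\bibitem[BK]{BK} B. Balsam and A. Kirillov, Jr., \emph{Kitaev's lattice model
and Turaev--Viro TQFTs}, arXiv preprint, 2012.
\bibitem[De]{De} P. Deligne, \emph{Cat\'egories tensorielles}, Mosc. Math. J. 2
(2002).
\bibitem[DM]{DM} P. Deligne and J. Milne, \emph{Tannakian categories}, in
Lecture Notes in Math. 900, Springer, 1982.
\bibitem[DW]{DW} R. Dijkgraaf and E. Witten, \emph{Topological gauge theories
and group cohomology}, Comm. Math. Phys. 129 (1990).
\bibitem[DR]{DR} S. Doplicher and J. Roberts, \emph{A new duality theory for
compact groups}, Invent. Math. 98 (1989).
\bibitem[DJ]{DJ} B. Durhuus and T. J\'onsson, \emph{Classification and
construction of unitary topological field theories in two dimensions}, J. Math.
Phys. 35 (1994).
\bibitem[EP]{EP} P. Etingof and D. Penneys, \emph{Rigidity of non-negligible
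objects of moderate growth in semisimple braided categories}, arXiv preprint,
2024.
\bibitem[FQ]{FQ} D. Freed and F. Quinn, \emph{Chern--Simons theory with finite
gauge group}, Comm. Math. Phys. 156 (1993).
\bibitem[FLS]{FLS} M. Freedman, L. Lov\'asz and A. Schrijver, \emph{Reflection
positivity, rank connectivity, and homomorphism of graphs}, J. Amer. Math. Soc.
20 (2007).
\bibitem[JF]{JF} T. Johnson-Freyd, \emph{On the classification of topological
orders}, Comm. Math. Phys. 393 (2022).
\bibitem[Ju]{Ju} A. Jucys, \emph{Symmetric polynomials and the center of the
symmetric group ring}, Rep. Math. Phys. 5 (1974).
\bibitem[Ki]{Ki} A. Kitaev, \emph{Fault-tolerant quantum computation by anyons},
Ann. Physics 303 (2003).
\bibitem[Kr]{Kr} M. Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999).
\bibitem[LKW]{LKW} T. Lan, L. Kong and X.-G. Wen, \emph{Classification of (3+1)D
bosonic topological orders: the case when pointlike excitations are all bosons},
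Phys. Rev. X 8 (2018).
\bibitem[LW]{LW} T. Lan and X.-G. Wen, \emph{Classification of 3+1D bosonic
topological orders (II): the case when some pointlike excitations are fermions},
Phys. Rev. X 9 (2019).
\bibitem[MW]{MW} J. McNamara and Z. Wang, \emph{Wormholes as red herrings:
reflection positivity and the reconstruction of unitary quantum field theories},
arXiv:2607.01322.
\bibitem[Mu]{Mu} M. M\"uger, \emph{Abstract duality theory for symmetric tensor
$*$-categories}, appendix to H. Halvorson, \emph{Algebraic quantum field
theory}, arXiv:math-ph/0602036.
\bibitem[Re]{Re} D. Reutter, \emph{Semisimple four-dimensional topological field
theories cannot detect exotic smooth structure}, J. Topol. 16 (2023).
\bibitem[RS]{RS} D. Reutter and C. Schommer-Pries, \emph{Semisimple field
theories detect stable diffeomorphism}, arXiv:2206.10031.
\bibitem[Sa]{Sa} S. Sawin, \emph{Direct sum decompositions and indecomposable
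TQFTs}, J. Math. Phys. 36 (1995).
\bibitem[SW]{SW} W. Sawin and M. M. Wood, \emph{Finite quotients of 3-manifold
groups}, Invent. Math. 237 (2024).
\bibitem[St]{St} R. Stong, \emph{Notes on cobordism theory}, Princeton
University Press, 1968.
\end{thebibliography}
\end{document}
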